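\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\DIV}{\operatorname{Div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\mm}{\mathfrak m}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\esssup}{\operatorname*{ess\,sup}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Weak solutions and viscous compensated integrability]
{Global finite-energy weak solutions to the compressible
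Navier--Stokes system on tori and bounded domains for
$\gamma>\frac d2-\frac{d}{4(d-1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Serre's determinant estimate for inviscid gases remains true,
with an arbitrarily small loss in the exponent, in the presence of a
square-integrable viscous stress. For the pressure $\rho^\gamma$ in
dimension $d$, the density is therefore locally in $L^q$ for every
$q<\gamma+1/d$, whatever $\gamma\ge1$. We deduce the existence of global
renormalized weak solutions with arbitrary finite-energy data, on tori and
on bounded domains, for all $d\ge3$ and $\gamma>\frac d2-\frac d{4(d-1)}$.
For $d\ge4$ this goes below the Lions--Feireisl threshold $d/2$. For $d=3$
it replaces the exponent $4/3$ of Hong, Peng and Zhu by $9/8$, the value
recently reached in the whole space by Liu and Zhang. We also prove that
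$9/8$ is optimal for the underlying estimate: among three-dimensional flows
whose pressure tensor is bounded below by $\rho^\gamma$, the energy bounds
control a velocity moment of order greater than two if and only if
$\gamma>9/8$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be the torus $\T^d=\R^d/\mathbb Z^d$ or a smooth bounded domain
in $\R^d$. We study the system
\begin{equation}\label{eq:cns}
\left\{
\begin{aligned}
&\partial_t\rho+\Div(\rho u)=0,\\
&\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla\rho^\gamma=\Div S(u),
\end{aligned}
\right.
\end{equation}
with $u=0$ on $\partial\Omega$ when there is a boundary. The viscosities are
constant:
\begin{equation}\label{eq:visc}
S(u)=\mu(\nabla u+\nabla u^{\mathsf T})+\lambda(\Div u)\Id,\qquad
\mu>0,\quad \lambda+\tfrac2d\mu\ge0 .
\end{equation}
Put $\nu=2\mu+\lambda$, $m=\rho u$ and $Q_T=(0,T)\times\Omega$. On the
torus, $H^1_0$ means $H^1$.

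Global weak solutions with large data were constructed by Lions
\cite{Lions}, for $\gamma\ge9/5$ if $d=3$ and for $\gamma>d/2$ if $d\ge4$.
Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} reached $\gamma>3/2$ for
$d=3$; see also \cite{Feireisl,FeireislBook}. Below $d/2$, the energy bounds
alone allow the kinetic energy to concentrate. Jiang and Zhang \cite{JZ}
treated all $\gamma>1$ under spherical symmetry. The critical case $d=2$,
$\gamma=1$ was treated by Plotnikov and Weigant \cite{PW}, and for general
data and renormalized solutions by Yu \cite{Yu}.

Two recent papers go below $3/2$ in three dimensions without symmetry. Hong,
Peng and Zhu \cite{HPZ} obtain $\gamma>4/3$ on $\T^3$, and remark without
proof that other domains can be handled. They test the momentum equation
with a transport map whose derivative is capped, and find $\rho\in L^q$ for
$q<\gamma+1/6$. Liu and Zhang \cite{LZ} obtain $\gamma>9/8$ on $\R^3$. They
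combine a projected determinant estimate with a covering argument to bound
the momentum in $L^2_tH^{-1+\sigma}_x$, and they show that any $\sigma>0$
suffices for compactness. These are the works closest to ours.

The inviscid model for such estimates is Serre's compensated integrability
\cite{Serre}. It bounds the space--time integral of $\rho^{1/d}P$ for a gas
with pressure $P$. Its proof uses a Monge--Amp\`ere potential whose Hessian
is merely a measure, and so cannot be paired with a stress in $L^2$. The cap
in \cite{HPZ} repairs this at the price of half the gain. Here we recover
the whole gain, up to the endpoint, in every dimension and in a local form.

\subsection{Main results}

The data satisfy
\begin{equation}\label{eq:data}
\rho_0\ge0,\qquad m_0=0\ \text{on }\{\rho_0=0\},\qquad
E_0=\int_\Omega\Big(\frac{|m_0|^2}{2\rho_0}
+\frac{\rho_0^\gamma}{\gamma-1}\Big)dx<\infty .\end{equation}
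Write $E(t)=\int_\Omega(\frac12\rho|u|^2+\frac{\rho^\gamma}{\gamma-1})$ and
$\mathcal D(t)=\mu\|\nabla u\|_2^2+(\lambda+\mu)\|\Div u\|_2^2$.

\begin{definition}\label{def:weak}
A \emph{finite-energy renormalized weak solution} is a pair with
$0\le\rho\in L^\infty(0,T;L^\gamma)$ and $u\in L^2(0,T;H^1_0)$ for all $T$,
such that:
\begin{enumerate}
\item $E(t)+\int_0^t\mathcal D\le E_0$ for almost every $t$;
\item the momentum equation holds with initial value $m_0$, against test
fields in $C_c^\infty([0,\infty)\times\Omega)$;
\item the equation
\begin{equation}\label{eq:ren}
\partial_tb(\rho)+\Div(b(\rho)u)+(\rho b'(\rho)-b(\rho))\Div u=0
\end{equation}
holds with initial value $b(\rho_0)$, against test functions in
$C_c^\infty([0,\infty)\times\overline\Omega)$, for $b(z)=z$ and for every
$b\in C^1([0,\infty))$ whose derivative has compact support.
\end{enumerate}
\end{definition}

Set
\[
\gamma_d=\frac d2-\frac d{4(d-1)},\qquad\text{so that}\qquad
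\gamma_3=\frac98,\quad\gamma_4=\frac53,\quad\gamma_5=\frac{35}{16}.
\]

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $\gamma>\gamma_d$, and assume \eqref{eq:visc} and
\eqref{eq:data}. Then \eqref{eq:cns} has a global finite-energy renormalized
weak solution in $\Omega$. If $\Omega=\T^3$, the solution also satisfies the
energy inequality required in \cite{HPZ}:
\begin{equation}\label{eq:diff}
-\int_0^\infty E\psi'\,dt+\int_0^\infty\mathcal D\psi\,dt\le E_0\psi(0),
\qquad 0\le\psi\in C_c^\infty([0,\infty)).
\end{equation}
\end{theorem}

The estimates behind this theorem hold in a larger class. It contains every
solution in the sense of Definition~\ref{def:weak}, as well as the usual
approximations with artificial pressure.

\begin{definition}\label{def:flow}
Let $T\ge1$. A \emph{$\gamma$-flow of size $N$} on $Q_T$ consists of
$\rho\ge0$, a velocity $u$, and symmetric tensors $\Pi,S$ with
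$\Pi\succeq\rho^\gamma\Id$, such that
\[
\partial_t\rho+\Div(\rho u)=0,\qquad
\partial_t(\rho u)+\Div(\rho u\otimes u+\Pi)=\Div S
\quad\text{in }\mathcal D'(Q_T),
\]
\[
\esssup_{0<t<T}\int_\Omega(\rho+\rho|u|^2+\tr\Pi)\,dx
+\int_{Q_T}(|S|^2+|u|^2+|\nabla u|^2)\le N .
\]
\end{definition}

\begin{theorem}\label{thm:est}
Consider a $\gamma$-flow of size $N$, and let
$0\le\chi\in C_c^\infty(\Omega)$. The constants below depend only on $N$,
$T$, $\Omega$, $\chi$ and the exponents.

\textup{(i)} If $d\ge2$ and $\gamma\ge1$, then for $0<s<1$
\begin{equation}\label{eq:pressure}
\int_{Q_T}\chi\,(\rho\det\Pi)^{s/d}\le C .
\end{equation}
In particular, $\int_{Q_T}\chi\rho^q\le C$ for $1\le q<\gamma+1/d$.

\textup{(ii)} If $d\ge3$ and $\gamma>\gamma_d$, then
\begin{align}
\int_{Q_T}\chi\,\rho|u|^{2+\delta}&\le C,
&&0<\delta<\frac{4(\gamma-\gamma_d)}{d\gamma-1},\label{eq:moment}\\
\|\chi m\|_{L^2(0,T;H^{-1+\sigma})}&\le C,
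&&0<\sigma<\frac{\gamma-\gamma_d}{\gamma+\frac1{2(d-1)}}.\label{eq:frac}
\end{align}

\textup{(iii)} If $d=3$ and $1\le\gamma\le9/8$, then for every $\delta>0$
there is a $\gamma$-flow of finite size on $(0,1)\times\T^3$, with $S=S(u)$,
for which $\int_{Q_1}\rho|u|^{2+\delta}=\infty$.
\end{theorem}

\begin{remark}
For $d=3$, part (i) doubles the gain $1/6$ of \cite{HPZ}. It exceeds the
classical gain $2\gamma/3-1$ when $\gamma<2$, and it gives
$\rho\in L^2_{\rm loc}$ when $\gamma>5/3$. It also excludes concentration of
the pressure for $\gamma\le9/8$, where the estimates of \cite{LZ} do not
apply. For $d=2$ and $\gamma=1$ it raises the exponent $7/6$ of \cite{PW}
to $3/2$.
\end{remark}

\begin{remark}
On $\R^3$ and away from $t=0$, a bound of the form \eqref{eq:frac} is proved
in \cite{LZ} under the additional restriction $\sigma<1/12$. The velocity
tails there correspond to
$\delta<\min\{\frac2{13},\frac{16\gamma-18}{16\gamma-7}\}$. The range
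$\delta<\frac{8\gamma-9}{6\gamma-2}$ in \eqref{eq:moment} is larger for
every $\gamma>9/8$.
\end{remark}

\begin{remark}
The expected range of existence for $d=3$ is $\gamma>1$. We do not prove
this, and we do not lower the number $9/8$ of \cite{LZ}. Part (iii) shows
that no estimate like \eqref{eq:moment} holds for $\gamma\le9/8$ if the
pressure enters only through the conditions of Definition~\ref{def:flow}.
In that example $\Pi$ is not a function of $\rho$, so it does not disprove
existence for \eqref{eq:cns}.
\end{remark}

\subsection{Proof strategy}

\subsubsection{The determinant estimate}
To bound the determinant of a positive space--time tensor on a set $E$, one
needs a convex function whose Hessian has large determinant on $E$. We build
it by lowering a given convex function, through an obstacle problem. The
viscous cost of this operation arises only on the set where the function is
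lowered. That set shrinks when the given function is made more convex, and
potentials already constructed for sets of larger mass supply the extra
convexity. This gives an induction on the mass of $E$. We cap the Hessian,
an idea taken from \cite{HPZ}. Since the pressure dominates the density, the
cap is reached on only a fraction of the mass.

\subsubsection{The kinetic energy}
By a trace inequality, kinetic energy can concentrate only on cubes of side
$r$ with mass about $r^{d-2}$ or more. Such mass cannot leave at once, and it
exerts pressure while it stays. The averaged stress then has one eigenvalue
bounded below by the kinetic energy, and $d-1$ eigenvalues bounded below by
the pressure. An auxiliary divergence-free tensor provides the time
direction. Auxiliary tensors were used in a similar way for inviscid gases
by Serre \cite{SerreMixed}.

\medskip
Section~\ref{sec:prelim} states the intermediate results.
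Section~\ref{sec:det} proves the determinant estimate and
Theorem~\ref{thm:est}(i)--(ii). Section~\ref{sec:limit} passes to the limit.
Appendix~\ref{app:example} proves Theorem~\ref{thm:est}(iii).

\section{Approximate Solutions and Main Estimates}\label{sec:prelim}

We start from the classical existence theory for large exponents.

\begin{lemma}\label{lem:approx}
Let $d\ge3$ and $\gamma>1$. Assume \eqref{eq:visc}, \eqref{eq:data} and
$\int\rho_0>0$. There are $\beta\ge d$, numbers $e_n\to0$ in $(0,1]$, and
global finite-energy renormalized weak solutions $(\rho_n,u_n)$ for the
pressure $P_n=\rho_n^\gamma+e_n\rho_n^\beta$, whose energy $E_n$ includes
$\int e_n\rho_n^\beta/(\beta-1)$, such that
\[
\rho_{0n}\to\rho_0\ \text{in }L^\gamma,\qquad
m_{0n}\to m_0\ \text{in }L^1,\qquad E_{0n}\to E_0 .
\]
On each $Q_T$ they are $\gamma$-flows of size independent of $n$. If
$\Omega=\T^3$, they can be chosen to satisfy \eqref{eq:diff} with
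$E_n,\mathcal D_n,E_{0n}$.
\end{lemma}

\begin{proof}
Take smooth positive $a_n\to\sqrt{\rho_0}$ in $L^{2\gamma}$, and
$b_n\in C_c^\infty(\Omega)$ with $b_n\to m_0/\sqrt{\rho_0}$ in $L^2$. Put
$\rho_{0n}=a_n^2$ and $m_{0n}=a_nb_n$. Fix $\beta>\max\{d,\gamma,4\}$ and
choose $e_n\to0$ with $e_n\int\rho_{0n}^\beta\to0$. Solutions for these data
exist by \cite[Theorem~7.2 and Section~7.5]{Lions}; see also
\cite[Sections~2--3]{FNP} and \cite[Chapter~7]{FeireislBook}. On $\T^3$ we
use instead the family of \cite[Lemma~2.1]{HPZ}, which has $\beta=3$ and
satisfies \eqref{eq:diff}.

The energy inequality bounds every term in Definition~\ref{def:flow} except
$\|u_n\|_2$. In a bounded domain, Poincar\'e's inequality bounds this term.
On the torus, conservation of mass and the $L^\gamma$ bound give
$|\{\rho_n(t)\ge c\}|\ge c$ for some $c>0$. Hence
$\|u_n\|_2\le C(\|\nabla u_n\|_2+\|\sqrt{\rho_n}u_n\|_2)$.
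\end{proof}

Let $D=d+1$ and $z=(t,x)$, with index $0$ for time. For a $D\times D$ matrix
$H$, let $H_x$ be its spatial block. Put $J_0=e_0\otimes e_0$ and
$J_x=\Id-J_0$. The row-wise space--time divergence is $\DIV$. On $\T^D$,
$|z|$ denotes the distance to the origin.

\begin{proposition}\label{prop:CI}
Let $d\ge2$. Let $A\succeq0$ and $\mathbb S$ be symmetric tensors on $\T^D$,
with $\mathbb S_{0i}=0$ for $0\le i\le d$, and suppose that
\[
\DIV(A-\mathbb S)=f,\qquad A+J_x\succeq A_{00}J_x .
\]
Here $f$ is a finite measure. Let $\mathfrak n$ be a nonnegative measure,
and assume
$\|A\|_1+\|\mathbb S\|_2+|f|(\T^D)+\mathfrak n(\T^D)\le N$. Then, for
$a,s\in(0,1)$,
\[
\int_{\T^D}\Big[\det\big(A+(|z|^{a-d}*\mathfrak n)\Id\big)\Big]^{s/d}dz
\le C(d,N,a,s).
\]
\end{proposition}

\begin{proposition}\label{prop:stab}
If $\gamma>\gamma_d$, a subsequence of the solutions in
Lemma~\ref{lem:approx} satisfies $\rho_n\to\rho$ in $L^1(Q_T)$ and
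$u_n\rightharpoonup u$ in $L^2(0,T;H^1_0)$ for all $T$. The limit has the
properties stated in Theorem~\ref{thm:main}.
\end{proposition}

We use Adams' trace inequality \cite{Adams} in the following form. Let
$d\ge3$, $d-2<\alpha\le d$ and $p=2\alpha/(d-2)$. If $w\ge0$ and
$\int_Bw\le Lr^\alpha$ for every ball $B$ of any radius $r$, then
\begin{equation}\label{eq:adams}
\Big(\int w|v|^p\Big)^{2/p}\le CL^{2/p}\|\nabla v\|_2^2,
\qquad v\in H^1(\R^d).
\end{equation}

We also use the chain rule of DiPerna and Lions \cite{DL}. Suppose that $v$
is bounded, $u\in L^2H^1_0$, $h\in L^2$, and $\partial_tv+\Div(vu)+h=0$ up
to the boundary, with bounded initial value $v_0$. Then, for $b\in C^1$,
\begin{equation}\label{eq:DL}
\partial_tb(v)+\Div(b(v)u)+(vb'(v)-b(v))\Div u+b'(v)h=0,
\end{equation}
with initial value $b(v_0)$. To reduce this to the interior statement,
extend all fields by zero outside $\Omega$, and by $(v,u,h)=(v_0,0,0)$ for
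$t<0$.

Fix a smooth radial probability density $\omega$ supported in the unit ball
of $\R^d$, and put $\omega_r=r^{-d}\omega(\cdot/r)$. The next lemma is a
variant of \cite[Lemma~5.1]{Lions}.

\begin{lemma}\label{lem:product}
Let $u_n\rightharpoonup u$ in $L^2H^1$ and $a_n\rightharpoonup a$ in
$L^p(Q_T)$, where $1<p\le2$. Suppose that $\partial_ta_n=\Div F_n+f_n$ with
$F_n,f_n$ bounded in $L^2L^1$, and that $a_nu_n$ is bounded in
$L^p_{\rm loc}$. Then $a_nu_n\rightharpoonup au$ in $L^p_{\rm loc}$.
\end{lemma}

\begin{proof}
Truncate the components of $u_n$ at height $L\in\mathbb N$ to obtain
$v_n^L$. Pass to a subsequence with $v_n^L\rightharpoonup v^L$ for all $L$
and $a_nu_n\rightharpoonup W$. For $\zeta\in C_c^\infty(Q_T)$ and fixed $r$,
the functions $\omega_r*(\zeta a_n)$ converge uniformly, by
Arzel\`a--Ascoli. As $r\to0$, $v_n^L-\omega_r*v_n^L\to0$ in
$L^{p'}_{\rm loc}$, uniformly in $n$. Hence $a_nv_n^L\rightharpoonup av^L$.
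Since $|\{|u_n|>L\}|\le CL^{-2}$, the difference $a_n(u_n-v_n^L)$ tends to
zero in $L^1_{\rm loc}$ as $L\to\infty$, uniformly in $n$. Thus
$av^L\to W$ in $L^1_{\rm loc}$. Also $v^L\to u$ in $L^1$, so $W=au$.
\end{proof}

\section{Obstacle Problems and Determinant Estimates}\label{sec:det}

The Hessian of a convex function is understood in the sense of Alexandrov.
Thus, at almost every $z$,
\begin{equation}\label{eq:alex}
\partial\Psi(z+y)\subset\nabla\Psi(z)+\nabla^2\Psi(z)y+B_{o(|y|)};
\end{equation}
see \cite[Theorem~14.25]{Villani}. Two convex functions have equal Hessians
almost everywhere on the set where they coincide.

\subsection{Periodic Obstacle Problem}

A \emph{background} is a convex function $\Phi(z)=\frac12z\cdot Qz+\phi(z)$
on $\R^D$, with $Q\succ0$ constant and $\phi\in C^{1,1}(\T^D)$. Fix
$0\le g\in L^\infty(\T^D)$. A continuous periodic function $w\ge0$ is
\emph{admissible} for $\Phi$ if $\Phi-w$ is convex and
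$\det\nabla^2(\Phi-w)\ge g$ almost everywhere.

We note two immediate facts. An admissible function remains admissible when
a convex function is added to the background. The minimum of two admissible
functions is admissible.

The following problem is related to partial transport \cite{CM} and to
projection onto densities with an upper bound \cite{DMSV}. The variation in
Step~3 is that of Gangbo \cite{Gangbo}.

\begin{lemma}\label{lem:obstacle}
If $\int_{\T^D}g<\det Q$, there is an admissible $w$ such that
\begin{equation}\label{eq:noncontact}
\int_{\T^D\cap\{w>0\}}\det\nabla^2\Phi\le\int_{\T^D}g .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Minimization.}
Let $Y=\R^D/Q\mathbb Z^D$, which has volume $\det Q$. Consider convex
functions $\Psi=\Phi-w$ with $w\ge0$ periodic. The difference
$\Psi^*-\Phi^*$ of the Legendre transforms is a function on $Y$, and it is
at least $\min w$. Put
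\[
\mathcal J(\Psi)=\int_Y(\Psi^*-\Phi^*)\,dy+\int_{\T^D}(\Psi-\Phi)g\,dz .
\]
The functions $\phi-w$ are periodic and uniformly semiconvex, hence
uniformly Lipschitz. Therefore $\mathcal J\ge(\det Q-\int g)\min w-C$, and a
minimizer $\Psi=\Phi-w$ exists by Arzel\`a--Ascoli.

Let $h_0=\Psi^*-\Phi^*$. For continuous $h\ge0$ on $Y$, the function
$\Psi_h=(\Phi^*+h)^*$ is a competitor, and $\Psi_h^*\le\Phi^*+h$. Thus
\begin{equation}\label{eq:variation}
0\le\int_Y(h-h_0)\,dy+\int_{\T^D}(\Psi_h-\Psi)g\,dz .
\end{equation}

\emph{Step 2: The noncontact set.}
Take $h=(h_0-\varepsilon)_+$. Then $\Psi_h\le\Psi+\varepsilon$, so
\eqref{eq:variation} gives
$\int_Y\min\{h_0,\varepsilon\}\le\varepsilon\int g$. Letting
$\varepsilon\to0$, we find $|\{h_0>0\}|\le\int g$. The definition of
$\Psi^*$ gives $h_0(\nabla\Phi(z))\ge w(z)$. The map
$\nabla\Phi:\T^D\to Y$ is Lipschitz. Almost every point of $Y$ has only one
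preimage, because $\Phi^*$ is differentiable almost everywhere. The area
formula now gives \eqref{eq:noncontact}.

\emph{Step 3: The determinant.}
Take $h=h_0+\varepsilon\zeta$ with $0\le\zeta\in C(Y)$. The quotient
$(\Psi_h-\Psi)/\varepsilon$ is bounded by $\|\zeta\|_\infty$. It tends to
$-\zeta(\nabla\Psi(z))$ wherever $\Psi$ is differentiable, since the
maximizers defining $\Psi_h(z)$ then tend to $\nabla\Psi(z)$. Hence
$\int\zeta(\nabla\Psi)g\le\int_Y\zeta$. It follows that
$\int_Bg\le|\partial\Psi(B)|$ for every small closed ball $B$. Shrink $B$ to
a Lebesgue point of $g$ at which \eqref{eq:alex} holds. This gives
$g\le\det\nabla^2\Psi$.
\end{proof}

The cap is imposed by a convex envelope. We use the known fact that this
operation preserves semiconcavity; compare \cite{KK}.

\begin{lemma}\label{lem:cap}
Let $w$ be admissible for $\Phi$, and let $\mathcal K\succ0$ be a constant
matrix with $\nabla^2\Phi\preceq\mathcal K$. There is $v\in C^{1,1}(\T^D)$
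with $0\le v\le w$ such that $H=\nabla^2(\Phi-v)$ satisfies
$0\preceq H\preceq\mathcal K$. At almost every point,
\[
\det H\ge g\qquad\text{or}\qquad\tr(\mathcal K^{-1}H)\ge1 .
\]
The first alternative holds almost everywhere on $\{w=0\}$.
\end{lemma}

\begin{proof}
Put $q(z)=\frac12z\cdot\mathcal Kz$ and $\Psi=\Phi-w$. Let $F$ be the convex
envelope of $q-\Psi$. Since $q-\Phi$ is convex, $v=F-(q-\Phi)$ lies between
$0$ and $w$. It is periodic, because an integer translation changes
$q-\Phi$ and $q-\Psi$ by the same affine function. Moreover,
\[
(\Phi-v)(z)=(q-F)(z)=\sup\sum_i\theta_i\big[\Psi(z+y_i)-q(y_i)\big],
\]
where the supremum is over finite convex combinations with
$\sum\theta_iy_i=0$. Thus both $F$ and $q-F$ are convex. This proves
$v\in C^{1,1}$ and $0\preceq H\preceq\mathcal K$.

Almost everywhere on $\{v=w\}$ we have $H=\nabla^2\Psi$, so $\det H\ge g$.
Suppose that $v(z)<w(z)$ and $\nabla^2F(z)\succ0$, and let $l$ be the
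tangent plane of $F$ at $z$. The sets $\{F<l+\varepsilon\}$ shrink to $z$ as
$\varepsilon\to0$. For small $\varepsilon$, the function
$\max\{F,l+\varepsilon\}$ is then a convex minorant of $q-\Psi$, contrary to
the maximality of $F$. Hence $\mathcal K-H$ is singular almost everywhere on
$\{v<w\}$. Since $H\succeq0$, this gives $\tr(\mathcal K^{-1}H)\ge1$.
\end{proof}

\subsection{Induction on the Mass}

In this subsection $A\succ0$ and $\mathbb S$ are smooth symmetric tensors on
$\T^D$, with $\mathbb S_{0i}=0$. Put $\varrho=A_{00}$ and
$\mm(E)=\int_E\varrho$. We assume, for some $\kappa\in(0,1]$,
\begin{equation}\label{eq:normal}
\DIV(A-\mathbb S)=0,\qquad A\succeq\kappa\varrho J_x,\qquad
\int\tr A\le1,\qquad\|\mathbb S\|_2\le1 .
\end{equation}
Write $\mathsf Q_j=2^jJ_0+J_x$.

\begin{lemma}\label{lem:induction}
For each $\varepsilon>0$ there are numbers
$\Lambda_j\le C(d,\kappa,\varepsilon)2^{j\varepsilon}$, $j\ge0$, with the
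following property. If $\mm(E)\le2^{-j}$, there are $\phi\in C^{1,1}(\T^D)$
and a set $E'$ with $\mm(E')\le2^{-j-2}$ such that
\begin{gather}
\Lambda_j\mathsf Q_j+\nabla^2\phi\succeq0,\qquad
\nabla_x^2\phi\preceq2^j\Lambda_j\Id,\qquad
\int|A:\nabla^2\phi|\le\Lambda_j,\label{eq:Pa}\\
\det(\Lambda_j\mathsf Q_j+\nabla^2\phi)\ge2^j\varrho
\quad\text{a.e. on }E\setminus E'.\label{eq:Pb}
\end{gather}
\end{lemma}

\begin{proof}
Fix an integer $k\ge1$, to be chosen at the end. Suppose that the property
holds for all indices below $j$. Put
\[
l=\max\{j-k,0\},\qquad L=3+2\sum_{i<l}\Lambda_i,\qquad g=2^j\varrho\ind_E .
\]
Then $\int g\le1$. Admissibility always refers to this $g$.

\emph{Step 1: Shrinking the noncontact set.}
For $0\le i\le l$ we construct backgrounds $\Phi_i$ and admissible functions
$w_i$ such that $U_i=\{w_i>0\}$ has $\mm(U_i)\le2^{-i}$. Start with
$\Phi_0=|z|^2$ and the function $w_0$ given by Lemma~\ref{lem:obstacle}.

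For $i<l$, apply the induction hypothesis with index $i$ to $U_i$. It gives
a function $\phi_i$ and an exceptional set $U_i'$. Define
\[
\Phi_{i+1}=\Phi_i+\Lambda_i\,z\cdot\mathsf Q_iz+2\phi_i .
\]
The added function is convex, and $\det\nabla^2\Phi_{i+1}\ge2^{i+2}\varrho$
on $U_i\setminus U_i'$. Let $w'$ be given by Lemma~\ref{lem:obstacle} for
$\Phi_{i+1}$, and put $w_{i+1}=\min\{w_i,w'\}$. By \eqref{eq:noncontact},
\[
\mm(U_{i+1})\le\mm(U_i')+2^{-i-2}\int_{\{w'>0\}}\det\nabla^2\Phi_{i+1}
\le2^{-i-1}.
\]

Finally, put $\Phi=\Phi_l+2^{l-1}t^2$ and $G=\nabla^2\Phi$. Apply
Lemma~\ref{lem:obstacle} once more, and take the minimum with $w_l$. We
obtain an admissible $w$ whose noncontact set $U=\{w>0\}$ satisfies
\begin{equation}\label{eq:U}
\mm(U)\le2^{-l},\qquad\int_U\det G\le1 .
\end{equation}

\emph{Step 2: Bounds for the background.}
By construction $G=Q+\nabla^2\phi^0$, where $Q$ is constant,
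$\phi^0=2\sum_{i<l}\phi_i$, and
\[
Q\preceq L\mathsf Q_l,\qquad G\succeq\mathsf Q_l,\qquad
G_x\preceq2^{l+1}L\,\Id,\qquad\int|A:\nabla^2\phi^0|\le L .
\]
All eigenvalues of $\mathsf Q_l^{-1/2}G\mathsf Q_l^{-1/2}$ are at least one.
Each is therefore at most their product, which is $2^{-l}\det G$. Together
with \eqref{eq:U}, this yields
\begin{equation}\label{eq:G}
\int_U\tr G_x\le d\,2^{-l},\qquad
\int_UA:G\le L\big(2^l\mm(U)+1\big)+L\le3L .
\end{equation}

\emph{Step 3: The viscous term.}
Let $M=C_0(L+2^k)$, where $C_0\ge8$ will depend only on $d$ and $\kappa$.
Put $K=2^jM$ and $\mathcal K=K_0J_0+KJ_x$. Since $2G_x\preceq K\Id$ and $G$
is bounded, $G\preceq\mathcal K$ for all large $K_0$. Let $v$ and
$H=G-\nabla^2v$ be given by Lemma~\ref{lem:cap}.

Almost everywhere outside $U$ we have $\nabla^2v=0$. Since
$\int\Delta_xv=0$, it follows that $\int_U\tr H_x=\int_U\tr G_x$. Both $G_x$
and $H_x$ lie between $0$ and $K\Id$. Hence
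\[
\int|\nabla_x^2v|^2\le\int_U\big(|G_x|^2+|H_x|^2\big)
\le2Kd\,2^{-l}\le2^{k+1}dM .
\]
By \eqref{eq:normal}, $\int A:\nabla^2v=\int\mathbb S:\nabla^2v$, and only
spatial derivatives occur on the right. Consequently
\begin{equation}\label{eq:H}
\int_UA:H\le3L+(2^{k+1}dM)^{1/2}\le\frac{\kappa M}8,
\end{equation}
provided $C_0$ is large enough. This bound does not depend on $K_0$.

\emph{Step 4: The exceptional set.}
Let $E'=U\cap\{\tr(\mathcal K^{-1}H)\ge1\}$. We have
$\kappa\varrho\tr H_x\le A:H$ and $\int H_{00}=Q_{00}$. Thus
\[
\mm(E')\le\frac1{\kappa K}\int_UA:H+\frac{\|\varrho\|_\infty Q_{00}}{K_0}
\le2^{-j-2}
\]
for large $K_0$. Outside $E'$, Lemma~\ref{lem:cap} gives $\det H\ge g$.

Take $\phi=\phi^0-v$ and $\Lambda_j=M$. Then
$\Lambda_j\mathsf Q_j+\nabla^2\phi\succeq H$ and
$\nabla_x^2\phi\preceq K\Id$. By \eqref{eq:G} and \eqref{eq:H},
\[
\int|A:\nabla^2\phi|\le L+\int_UA:(G+H)\le4L+M/8\le M .
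\]
This proves \eqref{eq:Pa} and \eqref{eq:Pb}.

\emph{Step 5: Growth of the constants.}
We have obtained
\[
\Lambda_j=C_0\Big(3+2^k+2\sum_{0\le i<j-k}\Lambda_i\Big).
\]
Choose $k$ with $2C_02^{-k\varepsilon}/(2^\varepsilon-1)\le1/2$. Induction
then gives $\Lambda_j\le2C_0(3+2^k)2^{j\varepsilon}$.
\end{proof}

\begin{lemma}\label{lem:smoothCI}
Under \eqref{eq:normal},
$\int\varrho^{1-s}(\det A)^{s/d}\le C(d,\kappa,s)$ for $0<s<1$.
\end{lemma}

\begin{proof}
Put $\Theta=(\det A)^{1/d}/\varrho$ and $E=\{\Theta>R\}$. If $\mm(E)>0$,
choose $j$ with $2^{-j-1}<\mm(E)\le2^{-j}$. Let
$H=\Lambda_j\mathsf Q_j+\nabla^2\phi$ be given by
Lemma~\ref{lem:induction}. Then $\int_EA:H\le3\Lambda_j$. On
$E\setminus E'$, the arithmetic--geometric mean inequality gives
\[
A:H\ge(\det A\det H)^{1/D}\ge R^{d/D}2^{j/D}\varrho .
\]
Since $\mm(E\setminus E')\ge2^{-j-2}$, we find
$(R2^{-j})^{d/D}\le C2^{j\varepsilon}$. Hence
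$\mm\{\Theta>R\}\le CR^{-1/(1+2\varepsilon)}$. For small $\varepsilon$ this
bounds $\int\varrho\,\Theta^s$.
\end{proof}

\subsection{Pressure Estimate}

\begin{proof}[Proof of Proposition~\ref{prop:CI}]
Let $h$ be periodic, smooth away from the origin, and radial near it, with
radial derivative $|z|^{a-d+1}$. The tensor $(\Delta h)\Id-\nabla^2h$ is
integrable and divergence-free. Near the origin its radial eigenvalue is
$d|z|^{a-d}$, and its other eigenvalues are $a|z|^{a-d}$. Adding a constant
multiple of $\Id$, we obtain a tensor $W$ with
\[
\DIV W=0,\qquad c|z|^{a-d}\Id\preceq W\preceq C|z|^{a-d}\Id .
\]
The measure $f$ has mean zero. Put $\xi=\Delta^{-1}f$ and
$B=\nabla\xi+\nabla\xi^{\mathsf T}-(\tr\nabla\xi)\Id$, with all derivatives
taken in $z$. Then $\DIV B=f$, and the bound for the gradient of the Green
function gives $|B|\le C|z|^{-d}*|f|$.

Let $\mathfrak n'=\mathfrak n+|f|+dz$ and $\Xi=|z|^{a-d}*\mathfrak n'\ge c$.
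For large $C_1$, the tensor $\widetilde A=A-B+C_1W*\mathfrak n'$ satisfies
\[
\DIV(\widetilde A-\mathbb S)=0,\qquad
(\Xi+1)\Id\preceq\widetilde A-A\preceq C\,\Xi\,\Id .
\]
Therefore
$\widetilde A\succeq(A_{00}+\Xi)J_x\succeq\kappa\widetilde A_{00}J_x$, with
$\kappa=\kappa(d,a)$. Also $\widetilde A\succeq\Id$ and
$\|\widetilde A\|_1\le C$. These properties are preserved by mollification.
Mollify $\widetilde A$ and $\mathbb S$, and divide both by a constant so
that \eqref{eq:normal} holds. Then $\varrho\ge c$, and
Lemma~\ref{lem:smoothCI} and Fatou's lemma give
$\int(\det\widetilde A)^{s/d}\le C$.
\end{proof}

By a finite covering, it suffices to prove Theorem~\ref{thm:est}(i)--(ii) on
a set $I_0\times B_0$. Here $I_0\subset(0,T)$ has length $1/4$, and $B_0$ is
a ball of radius at most $1/16$ with $3B_0\Subset\Omega$. Take a cutoff
$0\le\chi_0\le1$ supported in $3B_0$ and equal to one on $2B_0$. Define
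\begin{equation}\label{eq:A}
A=\ind_{I_0}\chi_0
\begin{pmatrix}\rho&m^{\mathsf T}\\ m&\rho u\otimes u+\Pi\end{pmatrix},
\qquad
\mathbb S=\ind_{I_0}\chi_0\begin{pmatrix}0&0\\0&S\end{pmatrix},
\end{equation}
and regard these as tensors on $\T^D$.

They satisfy the hypotheses of Proposition~\ref{prop:CI}. Indeed,
$\rho^\gamma+1\ge\rho$ gives $A+J_x\succeq A_{00}J_x$. If $\ind_{I_0}$ is
replaced by a smooth cutoff $\eta(t)$ with $\|\eta'\|_1\le2$, then
$\|\DIV(A-\mathbb S)\|_1\le C$, because $\rho$ and $m$ are bounded in
$L^\infty L^1$. Letting $\eta\to\ind_{I_0}$ shows that $\DIV(A-\mathbb S)$
is a measure of mass at most $C$.

\begin{proof}[Proof of Theorem~\ref{thm:est}\textup{(i)}]
On $I_0\times B_0$ we have $\det A=\rho\det\Pi\ge\rho^{1+d\gamma}$. Apply
Proposition~\ref{prop:CI} with $\mathfrak n=0$.
\end{proof}

\subsection{Kinetic-Energy Estimate}

Let $d\ge3$. For dyadic $r$, let $\mathcal C_r$ be the family of dyadic cubes
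of side $r$ that meet $B_0$. Fix a dyadic $r_0\le1/16$ so small that
$3K\subset2B_0$ for all $K\in\mathcal C_r$ and $r\le r_0$. Define
\[
\mathcal H(r,M)=\int_{I_0}\sum_{K\in\mathcal C_r}
\ind_{\{\int_K\rho(t)>M\}}\int_K\rho|u|^2\,dx\,dt ,
\]
and put
\[
\Gamma=\gamma+\frac1{2(d-1)},\qquad\alpha_*=\frac{1+d(\gamma-1)}\Gamma .
\]
A computation gives $\alpha_*<d$ and
\begin{equation}\label{eq:alpha}
\alpha_*-(d-2)=\frac{2(\gamma-\gamma_d)}\Gamma .
\end{equation}

\begin{lemma}\label{lem:heavy}
For $\alpha<\alpha_*$, $r\le r_0$ and $M>0$, we have
$\mathcal H(r,M)\le C_\alpha\min\{1,(r^\alpha/M)^\Gamma\}$.
\end{lemma}

\begin{proof}
The bound $\mathcal H\le N$ is clear, and we may assume $M\le N$. Divide
$I_0$ into intervals $I$ of length $r$. For $Z=I\times K$ put
\[
k_Z=\int_{I\times3K}\rho|u|^2,\qquad p_Z=\int_{I\times3K}\rho^\gamma,\qquad
q_Z=k_Z^{\,b}\,p_Z,\qquad b=\frac1{d-1}.
\]

\emph{Step 1: The averaged determinant.}
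Let $A_r$ be the convolution of \eqref{eq:A} with the uniform probability
density on $[-2r,2r]^D$. With the same convolution of $\mathbb S$, it
satisfies the hypotheses of Proposition~\ref{prop:CI}. On $Z$,
\[
(A_r)_x\succeq cr^{-D}\Big(p_Z\Id+\int_{I\times3K}\rho u\otimes u\Big),
\qquad\text{so}\qquad
\det(A_r)_x\ge cr^{-Dd}p_Z^{d-1}k_Z .
\]
Let $q=\sum_Zq_Z$, which we may assume positive. Let $\mathfrak n$ give mass
$q_Z/q$ to the center of each $Z$. Then $\Xi=|z|^{a-d}*\mathfrak n$ is at
least $cr^{a-d}q_Z/q$ on $Z$. Since $A_r\succeq0$, on $Z$ we have
\[
\det(A_r+\Xi\,\Id)\ge\det(A_r+\Xi J_0)\ge\Xi\det(A_r)_x
\ge c\,r^{a-d-Dd}\,q_Z^d/q .
\]
Apply Proposition~\ref{prop:CI}, and use $\sum q_Z^s\ge q^s$. This gives
\[
r^{D(1-s)+as/d}\big(r^{-1}q^{(d-1)/d}\big)^s\le C .
\]
Taking $a$ near zero and $s$ near one, we obtain for every $\varepsilon>0$
\begin{equation}\label{eq:sumq}
\sum_Zq_Z\le C_\varepsilon r^{1+b-\varepsilon}.
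\end{equation}

\emph{Step 2: Persistence of mass.}
Let $I_Z=\{t\in I:\int_K\rho(t)>M\}$, let $\tau_Z=|I_Z|$, and put
$h_Z=\int_{I_Z\times K}\rho|u|^2$. Then
\[
\mathcal H(r,M)=\sum_Zh_Z,\qquad h_Z\le\min\{k_Z,N\tau_Z\}.
\]
Suppose $h_Z>0$. Take a cutoff $0\le\xi\le1$, supported in $3K$ and equal to
one on $K$, with $|\nabla\xi|\le C/r$. Put $y(t)=\int\xi^2\rho$. The
continuity equation gives
$|y'|\le Cr^{-1}y^{1/2}(\int_{3K}\rho|u|^2)^{1/2}$. Hence
\[
\big|\sqrt{y(t)}-\sqrt{y(t')}\big|\le Cr^{-1}|t-t'|^{1/2}k_Z^{1/2},
\qquad t,t'\in I .
\]
Thus $y\ge M/4$ on $I_Z$, and also on a subinterval of $I$ of length at
least $c\min\{r,Mr^2/k_Z\}$. At such times Jensen's inequality gives
$\int_{3K}\rho^\gamma\ge cp_0$, where $p_0=M^\gamma r^{d(1-\gamma)}$.

If $Mr^2/k_Z\le r$, a geometric mean of the two time measures gives
\[
q_Z\ge cp_0\,k_Z^b\,\tau_Z^{1-b/2}\Big(\frac{Mr^2}{k_Z}\Big)^{b/2}
\ge cp_0M^{b/2}r^bh_Z .
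\]
Otherwise, using $\tau_Z\le r$ and $M\le N$,
\[
q_Z\ge cp_0\,k_Z^b\,r\ge cp_0\,k_Z^b\,\tau_Z^{1-b}r^b\ge cp_0M^{b/2}r^bh_Z .
\]
Sum over $Z$ and use \eqref{eq:sumq}. The result is
$\mathcal H(r,M)\le C_\varepsilon r^{1+d(\gamma-1)-\varepsilon}M^{-\Gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:est}\textup{(ii)}]
By \eqref{eq:alpha}, we may fix $d-2<\alpha<\alpha'<\alpha_*$.

\emph{Step 1: The velocity moment.}
For $L\ge1$, let $\mathcal G$ be the set of $(t,x)\in I_0\times B_0$ such
that $\int_K\rho(t)\le Lr^\alpha$ whenever $x\in K\in\mathcal C_r$ and
$r\le r_0$. Lemma~\ref{lem:heavy}, with exponent $\alpha'$, gives
\[
\int_{(I_0\times B_0)\setminus\mathcal G}\rho|u|^2
\le\sum_{r\le r_0}\mathcal H(r,Lr^\alpha)\le CL^{-\Gamma}.
\]
At almost every time, $\rho\ind_{\mathcal G}$ has mass at most $Lr^\alpha$
in every dyadic cube of side $r\le r_0$. Its mass in any ball of radius $r$
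is therefore at most $CLr^\alpha$. Put $\vartheta=(d-2)/\alpha\in(0,1)$.
H\"older's inequality and \eqref{eq:adams}, applied to $\chi_0u$, give
\[
\int\ind_{\mathcal G}\rho|u|^{4-2\vartheta}dx
\le N^{1-\vartheta}
\Big(\int\ind_{\mathcal G}\rho|u|^{2/\vartheta}dx\Big)^{\vartheta}
\le CL^\vartheta\|u\|_{H^1}^2 .
\]
For $R\ge1$, choose $L=R^{2(1-\vartheta)/(\Gamma+\vartheta)}$. Then
\[
\int_{I_0\times B_0}\ind_{\{|u|>R\}}\rho|u|^2
\le C\big(L^{-\Gamma}+L^\vartheta R^{-2(1-\vartheta)}\big)
\le CR^{-2\Gamma(1-\vartheta)/(\Gamma+\vartheta)} .
\]
As $\alpha\uparrow\alpha_*$, the number
$2\Gamma(1-\vartheta)/(\Gamma+\vartheta)$ tends to
$4(\gamma-\gamma_d)/(d\gamma-1)$. Integration in $R$ proves
\eqref{eq:moment}.

\emph{Step 2: The momentum.}
Let $\chi$ be supported in $B_0$. By Cauchy--Schwarz,
\[
\|\omega_r*(\chi m)\|_2^2
\le Cr^{-d}\sum_{K\in\mathcal C_r}\Big(\int_K|m|\Big)^2
\le Cr^{-d}\sum_{K\in\mathcal C_r}\int_K\rho\int_K\rho|u|^2 .
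\]
The integral of the last sum over $I_0$ equals
$\int_0^\infty\mathcal H(r,M)\,dM$. This is at most $Cr^\alpha$, because
$\Gamma>1$. For $0<\sigma<1$, summing over dyadic $r$, we have
$\sum_{r\le r_0}r^{2-2\sigma}|\widehat\omega(r\xi)|^2
\ge c(1+|\xi|)^{2\sigma-2}$. Therefore
\[
\|\chi m\|_{L^2(I_0;H^{-1+\sigma})}^2
\le C\sum_{r\le r_0}r^{\alpha-(d-2)-2\sigma}.
\]
By \eqref{eq:alpha}, the series converges for $\sigma$ as in
\eqref{eq:frac} and $\alpha$ close to $\alpha_*$.
\end{proof}

\section{Effective Viscous Flux and Nonlinear Convergence}\label{sec:limit}

We prove Proposition~\ref{prop:stab}. That \eqref{eq:frac} suffices for
compactness was shown on $\R^3$ in \cite{LZ}. We give a local proof. As in
\cite{HPZ}, we estimate the high-frequency part of the effective flux. The
final entropy argument is that of \cite{Feireisl,FNP}.

Let $(\rho_n,u_n)$ be as in Lemma~\ref{lem:approx}. Subsequences are chosen
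diagonally in $T$ and in the truncation level $k$. In this section
\emph{locally} means on $(0,T)\times\Omega'$ for every
$\Omega'\Subset\Omega$; on the torus this includes $\Omega'=\Omega$. We may
assume that $\rho_n\rightharpoonup\rho$ in $L^\gamma(Q_T)$, that
$u_n\rightharpoonup u$ in $L^2H^1_0$, and that $\rho_n$ generates a Young
measure. Its expectation is written $\av{\cdot}$, with variable $z\ge0$. An
overline denotes a weak limit.

\begin{lemma}\label{lem:limits}
For some $p>1$, locally and weakly in $L^p$,
\[
P_n\rightharpoonup\av{z^\gamma},\qquad m_n\rightharpoonup\rho u,\qquad
\rho_nu_n\otimes u_n\rightharpoonup\rho u\otimes u .
\]
Moreover, $e_n\rho_n^\beta\to0$ locally in $L^1$.
\end{lemma}

\begin{proof}
Put $\beta'=\max\{\beta,\gamma\}$. Where $\rho_n\ge1$ we have
$P_n\le2\rho_n^{\beta'}$. Thus
$P_n^{1+1/(d\beta')}\le C(1+\rho_n^{1/d}P_n)$ everywhere, and
\eqref{eq:pressure} bounds $P_n$ locally in some $L^p$ with $p>1$. Since
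$e_n\rho_n^\beta\to0$ in measure, the assertions about the pressure follow.
Next,
\[
\rho_n|u_n|^2=(\rho_n|u_n|^{2+\delta})^{2/(2+\delta)}
\rho_n^{\delta/(2+\delta)} .
\]
By \eqref{eq:moment} and $\gamma>1$, this is locally bounded in some $L^p$
with $p>1$. Also $m_n$ is bounded in $L^\infty L^{2\gamma/(\gamma+1)}$.
Apply Lemma~\ref{lem:product} with $a_n=\rho_n$, and then with the
components of $m_n$.
\end{proof}

Let $T_k(z)=kT_1(z/k)$, where $T_1$ is smooth, concave and nondecreasing,
with $T_1(z)=z$ for $z\le1$ and $T_1(z)=2$ for $z\ge3$. Put
$a_k=zT_k'-T_k$.

\begin{lemma}\label{lem:flux}
Almost everywhere in $Q_T$,
\begin{equation}\label{eq:flux}
C_k:=\av{z^\gamma T_k}-\av{z^\gamma}\av{T_k}
=\nu\big(\overline{T_k(\rho_n)\Div u_n}-\av{T_k}\Div u\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $k$ and $\zeta\in C_c^\infty(Q_T)$. Constants may depend on both. The
functions $g_n=T_k(\rho_n)$ and $h_n=a_k(\rho_n)\Div u_n$ satisfy
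\begin{equation}\label{eq:gn}
\partial_tg_n+\Div(g_nu_n)+h_n=0 .
\end{equation}
By Newton's theorem, there is $\mathcal N\in C_c^\infty(\R^d)$ with
$\Delta\mathcal N=\omega_1-\omega_2$. For small $r$, put
$\mathcal N_r=r^{2-d}\mathcal N(\cdot/r)$ and $\phi=\mathcal N_r*g_n$. Then
\[
\Delta\phi=(\omega_r-\omega_{2r})*g_n,\qquad|\nabla\phi|\le Cr .
\]
The field $V=\zeta\nabla\phi$ has bounded spatial derivatives, and
$\partial_tV\in L^2L^\infty$. It is therefore an admissible test in the
momentum equation. Integration by parts gives
\[
\int S(u_n):\nabla V=\nu\int\Div u_n\Div V
+\mu\int(\nabla u_n-\nabla u_n^{\mathsf T}):\nabla V .
\]
The matrix $\nabla^2\phi$ is symmetric, and every term containing a
derivative of $\zeta$ is $O(r)$. With $F_n=P_n-\nu\Div u_n$, we obtain
\[
\int\zeta F_n\Delta\phi=-\int\zeta m_n\cdot B+O(r),
\qquad B=\partial_t\nabla\phi+(\nabla^2\phi)u_n .
\]
By \eqref{eq:gn},
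\[
B(x)=\int\nabla^2\mathcal N_r(x-y)[u_n(x)-u_n(y)]g_n(y)\,dy
-\nabla\mathcal N_r*h_n(x).
\]
We have $\|\nabla^i\mathcal N_r\|_1\le Cr^{2-i}$ and
$\|u_n-u_n(\cdot-y)\|_2\le|y|\|\nabla u_n\|_2$. Applying these bounds to the
formula for $B$ and to its gradient gives
\[
\|\zeta B\|_{L^2L^2}\le Cr,\qquad\|\zeta B\|_{L^2H^1}\le C .
\]
Thus $\|\zeta B\|_{L^2H^{1-\sigma}}\le Cr^\sigma$. For fixed $n$ we have
$m_n\in L^2(Q_T)$, since $\beta\ge d$. The integral of $m_n\cdot\zeta B$ is
therefore a Sobolev pairing, and \eqref{eq:frac} bounds it by $Cr^\sigma$.
Summing over $r=a/2,a/4,\dots$ yields
\[
\Big|\int\zeta F_n(g_n-\omega_a*g_n)\Big|\le Ca^\sigma
\]
for small $a$, uniformly in $n$. For fixed $a$, \eqref{eq:gn} and
Arzel\`a--Ascoli show that $\omega_a*g_n\to\omega_a*\av{T_k}$ uniformly on
the support of $\zeta$. Let $n\to\infty$ and then $a\to0$. By
Lemma~\ref{lem:limits}, this gives \eqref{eq:flux}.
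\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
\emph{Step 1: Oscillations.}
For $z\ge0$,
\[
|T_k(z)-T_k(\rho)|^{\gamma+1}\le(z^\gamma-\rho^\gamma)(T_k(z)-T_k(\rho)).
\]
The expectation of the right side is
$C_k+(\av{z^\gamma}-\rho^\gamma)(\av{T_k}-T_k(\rho))$, which is at most
$C_k$ by Jensen's inequality. In particular $C_k\ge0$. Put
$X_k=\int_{Q_T}\av{|T_k-T_k(\rho)|^{\gamma+1}}$. By \eqref{eq:flux},
\[
X_k\le\nu\lim_n\int_{Q_T}(T_k(\rho_n)-\av{T_k})\Div u_n
\le CX_k^{1/(\gamma+1)} .
\]
Hence $X_k\le C$, and
\begin{equation}\label{eq:osc}
\|T_k(\rho)-\av{T_k}\|_{\gamma+1}
+\limsup_n\|T_k(\rho_n)-\av{T_k}\|_{\gamma+1}\le C
\end{equation}
uniformly in $k$. Both $T_k(\rho)$ and $\av{T_k}$ tend to $\rho$ in
$L^1(Q_T)$. Since $\gamma+1>2$, their difference tends to zero in
$L^2(Q_T)$.

\emph{Step 2: Renormalization.}
The sequence $m_n$ is bounded in $L^{2\gamma/(\gamma+1)}(Q_T)$. So the
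continuity equation passes to the limit, including its initial term and
tests up to the boundary. By Lemma~\ref{lem:product}, the same is true of
\eqref{eq:gn}:
\[
\partial_t\av{T_k}+\Div(\av{T_k}u)+\overline{a_k(\rho_n)\Div u_n}=0,
\]
with initial value $T_k(\rho_0)$. Apply \eqref{eq:DL} with a function $b$
such that $b'=0$ on $[L,\infty)$. If $k\ge2L$, then on $\{\av{T_k}\le L\}$,
\[
|a_k(\rho_n)|\le T_k(\rho_n)\ind_{\{\rho_n>k\}}
\le2|T_k(\rho_n)-\av{T_k}|\ind_{\{\rho_n>k\}} .
\]
Since $|\{\rho_n>k\}|\le C/k$, H\"older's inequality and \eqref{eq:osc} give
\[
\big\|b'(\av{T_k})\overline{a_k(\rho_n)\Div u_n}\big\|_1
\le Ck^{\frac1{\gamma+1}-\frac12}\longrightarrow0 .
\]
Letting $k\to\infty$ proves \eqref{eq:ren} for $(\rho,u)$.

\emph{Step 3: Strong convergence of the density.}
Put $L_k(z)=z\int_1^zT_k(s)s^{-2}ds$, so that $zL_k'-L_k=T_k$. This function
is affine for $z\ge3k$. Cutting off $T_k$ near zero in its definition gives
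$C^1$ functions $b$ for which $b\to L_k$ and $zb'-b\to T_k$ uniformly. Hence
\eqref{eq:ren} holds for $L_k$, both for $\rho_n$ and for $\rho$. Integrate
these equations over $\Omega$, subtract, and let $n\to\infty$. The initial
terms cancel. By \eqref{eq:flux}, for almost every $t$,
\[
\int_\Omega\big(\av{L_k}-L_k(\rho)\big)(t)+\frac1\nu\int_{Q_t}C_k
=\int_{Q_t}(T_k(\rho)-\av{T_k})\Div u .
\]
The right side tends to zero by Step~1. Also
$|z\log z-L_k(z)|\le Ck^{1-\gamma}z^\gamma$. It follows that
$\int_\Omega(\av{z\log z}-\rho\log\rho)\le0$. By strict convexity, the Young
measure is a Dirac mass. Thus $\rho_n\to\rho$ in $L^1(Q_T)$, and
$\av{z^\gamma}=\rho^\gamma$.

\emph{Step 4: Momentum and energy.}
Lemma~\ref{lem:limits} now gives the momentum equation with its initial
term. The energy is convex and lower semicontinuous in $(\rho,m)$, and so is
the dissipation in $u$. Integrating the approximate energy inequality
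against nonnegative functions of time therefore gives
Definition~\ref{def:weak}(1). On $\T^3$, Lemma~\ref{lem:limits} also gives
$E_n\rightharpoonup E$ in $L^1(0,T)$, so \eqref{eq:diff} passes to the
limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\rho_0=0$, take $\rho=0$ and $u=0$. In all other cases, combine
Lemma~\ref{lem:approx} with Proposition~\ref{prop:stab}.
\end{proof}

\appendix
\section{Optimality of the Exponent \texorpdfstring{$9/8$}{9/8}}
\label{app:example}

We prove Theorem~\ref{thm:est}(iii). The construction uses nested
space--time cells. The pressure of a cell slowly accelerates small groups of
particles. Each group returns its impulse during a much shorter time, and so
creates a higher pressure in a smaller cell. Since
$1+\rho^{9/8}\ge\rho^\gamma$, it suffices to arrange
$\Pi\succeq(1+\rho^{9/8})\Id$.

\medskip
\emph{Step 1: Two stress fields.}
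Let $\mathsf F(y)=y\otimes y/|y|^4$ and $R=9/10$. If $\mathcal V$ is the
union of the segments joining $0$ to a set $\mathcal S\subset\partial B_R$,
integration along rays gives
\begin{equation}\label{eq:fan}
\int_{\mathcal V}R^2\mathsf F:\nabla\varphi
=\int_{\mathcal S}\frac yR\cdot\big(\varphi(y)-\varphi(0)\big)\,dS(y).
\end{equation}
Hence $\mathsf C=(R^2\mathsf F-\Id)\ind_{B_R}$ is divergence-free.

Let $e$ range over the six vectors $\pm e_i$. The balls $B_R(e)$ cover the
sphere $|x|=3^{-1/2}$. The set
$G=B_{3^{-1/2}}\setminus\bigcup_e\overline{B_R(e)}$ contains $B_{1/10}$, and
its boundary consists of six pieces $\mathcal S_e\subset\partial B_R(e)$.
Let $\mathcal V_e$ be the union of the segments from $e$ to $\mathcal S_e$,
and put
\[
\Sigma=\ind_G\Id+R^2\sum_e\ind_{\mathcal V_e}\mathsf F(\cdot-e).
\]
When we compute $\Div\Sigma$ by \eqref{eq:fan}, the surface terms cancel. By
symmetry there is $c_0>0$ such that
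\begin{equation}\label{eq:Sigma}
\Div\Sigma=-c_0\sum_ee\,\delta_e,\qquad
\Sigma\succeq\ind_{B_{1/10}}\Id,\qquad
\Sigma'-\Sigma\succeq-7\,\ind_{B_2}\Id ,
\end{equation}
where $\Sigma'=\sum_e\mathsf C(\cdot-e)$ is divergence-free. Write
$\Sigma_X=X^{-2}\Sigma(\cdot/X)$, and define $\Sigma'_X$ in the same way.

\medskip
\emph{Step 2: The cells.}
Let $\theta=10^{-3}$, and let $b\ge\theta^{-2}$ be an integer. Put
\[
\ell_j=b^{-j}/100,\qquad\tau_j=b^{-3j}/2,\qquad p_j=(\theta b^3)^j .
\]
A cell of generation $j$ is a cylinder $Z=I_Z\times B(x_Z,\ell_j)$, where
$I_Z=\{|t-t_Z|<\tau_j\}$. Put $B_Z^*=B(x_Z,50\ell_j)$. There is one cell of
generation zero, with $t_Z=1/2$.

Each cell $Y$ of generation $j-1$ is given $n$ children, where
$c_1b^3\le n\le b^3/4$ and $c_1>0$ is an absolute constant. We choose their
balls $B_Z^*$ disjoint and contained in $B(x_Y,\ell_{j-1})$. We choose their
intervals $I_Z$ disjoint and contained in $\{|t-t_Y|<\tau_{j-1}/4\}$. Thus
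the balls $B_Z^*$ of one generation are disjoint, and so are the intervals.
Define
\[
\mathcal R=\sum_{j\ge0}\ \sum_{Z\text{ of generation }j}p_j\ind_Z .
\]
Then $\int\mathcal R\,dx\le C\sum_j\theta^j$ at every time. From now on,
constants may depend on $b$ and the viscosities, but not on $j$.

\medskip
\emph{Step 3: The particles.}
Fix a cell $Z$ of generation $j\ge1$, with parent $Y$. Write $\ell=\ell_j$,
$\tau=\tau_{j-1}$ and $J=\{|t-t_Y|<\tau/2\}$. Put
\[
f=c_0p_{j-1}\ell^2,\qquad M=f\tau^2/\ell,\qquad
g(t)=f\big(\tfrac12b^3\ind_{I_Z}-\ind_J\big).
\]
Then $\int g\,dt=0$, and
\[
\tau\asymp\ell^3,\qquad p_{j-1}\asymp\theta^j\ell^{-3},\qquad
M\asymp\theta^j\ell^4 .
\]
Solve $MX''=g$, with $X=21\ell$ and $X'=0$ before $J$. Then $X'=0$ outside
$J$, $|X'|\le\ell/\tau$, and $20\ell\le X\le22\ell$. Also
$|X'|\ge\ell/(8\tau)$ on the interval $(t_Y-3\tau/8,\,t_Y-\tau/4)$.

Choose a smooth radius $s(t)$ as follows. It equals $\ell^4$ on $J$. Moving
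away from $J$ in either direction, it grows to $\ell^2$ at the end of $I_Y$.
It then grows to $\ell^{7/4}$ during a time $\ell^2$, and stays constant
beyond that. Each transition is a rescaling of one fixed monotone profile.

For each of the six vectors $e$, put $y=x-x_Z-Xe$ and define
\[
\rho=M\omega_s(y),\qquad u=\xi(y/s)\big(X'e+s'y/s\big),\qquad
\pi=Ms''s^{-2}\widetilde\omega(y/s).
\]
Here $\xi\in C_c^\infty(B_2)$ equals one on $B_1$, and $\widetilde\omega$ is
the compactly supported radial function with
$\nabla\widetilde\omega(y)=-y\,\omega(y)$. These fields satisfy the
continuity equation and
\begin{equation}\label{eq:particle}
\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla\pi=g\,e\,\omega_s(y).
\end{equation}
The supports of all particles of all generations are disjoint. From now on,
$\rho,u,\pi$ denote the sums over all particles. On the support of a
particle belonging to $Z$,
\begin{equation}\label{eq:Phi}
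\rho^{9/8}+|\pi|+|S(u)|\le C\Phi_Zs^{-2},\qquad
\Phi_Z:=M^{9/8}s^{-11/8}+M|s''|+s(|s'|+|X'|).
\end{equation}

\medskip
\emph{Step 4: The confining force.}
We claim that there are numbers $\eta_j$ with $\sum\eta_j<\infty$ such that
\begin{equation}\label{eq:draw}
\Phi_Z\,\ell^{-2}\le\eta_j(1+\mathcal R)\quad\text{on }(0,1)\times B_Z^* .
\end{equation}
Only large $j$ need be considered. There are three cases.

If $t\in I_Y$, then $s\ge\ell^4$ and
$\Phi_Z\le C(\theta^{9j/8}\ell^{-1}+1)$. Since $\mathcal R\ge p_{j-1}$, the
ratio of $\Phi_Z\ell^{-2}$ to $\mathcal R$ is at most
$C(\theta^{j/8}+\ell\theta^{-j})$. The exponent $9/8$ is critical in this
case.

If $t$ lies outside $I_Y$ but within distance $\ell^2$ of it, then
$\ell^2\le s\le\ell^{7/4}$ and $\Phi_Z\le C\ell^{3/2}$. For large $j$, such
times lie in the interval of the ancestor of generation
$\lfloor j/2\rfloor$. Hence $\mathcal R\ge c\,\theta^{j/2}\ell^{-3/2}$, and
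the ratio is at most $C\ell\theta^{-j/2}$.

At all other times $s=\ell^{7/4}$ and the particles are at rest, so
$\Phi_Z\ell^{-2}\le C\ell^{3/32}$. Since $b\ge\theta^{-2}$, all three bounds
are summable in $j$. This proves \eqref{eq:draw}.

\medskip
\emph{Step 5: The pressure tensor.}
With constants $p_*$ and $C_2$, define
\[
\Pi=(p_*+\pi)\Id+S(u)+\sum_Z\Big(\omega_s*\Big[\frac g{c_0}\Sigma_X
+\Big(\frac f{c_0}\ind_J+C_2\Phi_Z\Big)\Sigma'_X\Big]\Big)(x-x_Z).
\]
The sum is over cells of positive generation. The contribution of $Z$,
including its share of $\pi$ and $S(u)$, has $L^1_x$ norm at most
$C(|g|+f\ind_J+\Phi_Z)\ell$. At a given time, the first two terms sum to
$O(\theta^j)$ over generation $j$. The last sums to $O(\eta_j)$, by
\eqref{eq:draw}. Thus the series converges in $L^\infty L^1$.

The matrix $\omega*\mathsf F$ is continuous and positive definite, so
$\omega_s*\mathsf F\succeq cs^{-2}\Id$ on $B_{2s}$. For large $C_2$, the
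$\mathsf F$-terms of $C_2\Phi_Z\,\omega_s*\Sigma'_X$ therefore dominate the
left side of \eqref{eq:Phi}. The remaining terms of that tensor are at least
$-C\Phi_Z\ell^{-2}\ind_{B_Z^*}\Id$. By \eqref{eq:Sigma}, the part
$\frac12b^3f\ind_{I_Z}$ of $g$ contributes at least $p_j\ind_Z\Id$. The
terms containing $f\ind_J$ contribute at least
$-\frac12p_{j-1}\ind_{I_Y\times B_Z^*}\Id$. Summing over all cells, we find
\[
\Pi-\rho^{9/8}\Id\succeq
\Big(p_*-1+\tfrac12\mathcal R-C\sum_Z\Phi_Z\ell^{-2}\ind_{B_Z^*}\Big)\Id .
\]
By \eqref{eq:draw}, the generations $j\ge j_0$ contribute at most
$(1+\mathcal R)/2$ to the last term when $j_0$ is large. The earlier
generations contribute a bounded function. Hence
$\Pi\succeq(1+\rho^{9/8})\Id$ for large $p_*$.

\medskip
\emph{Step 6: The size and the moment.}
Generation $j$ contains $n^j\le C4^{-j}\ell^{-3}$ cells, so its mass is
$O(\ell)$. At any time, at most $n$ of these cells have $t\in I_Y$. Their
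kinetic energy is at most $CM\ell^{-4}\le C\theta^j$. The other particles
have speed $O(\ell^{-1/4})$ and total kinetic energy $O(\ell^{1/2})$. Each
particle contributes to $\|u\|_{L^2H^1}^2$ at most
\[
C\int s\,(|X'|^2+|s'|^2)\,dt\le C(\ell^3+\ell^{13/4}),
\]
so generation $j$ contributes $O(4^{-j})$.

All these bounds are summable. We may therefore add the continuity equations
and the equations \eqref{eq:particle}. By the first identity in
\eqref{eq:Sigma}, $(\rho,u,\Pi,S(u))$ is a $\gamma$-flow of finite size. On
the other hand, generation $j$ contributes to
$\int_{Q_1}\rho|u|^{2+\delta}$ at least
\[
c\,n^j\,\tau M\Big(\frac\ell\tau\Big)^{2+\delta}
\ge c\,(c_1\theta b^{2\delta})^j .
\]
Choosing $b$ with $c_1\theta b^{2\delta}>1$ makes the integral infinite.
\qed

\end{document}
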